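\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,amsthm}
\usepackage[margin=1.1in]{geometry}
\allowdisplaybreaks[4]
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\ep}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bn}{\mathbf n}
\newcommand{\bF}{\mathbf F}
\newcommand{\bH}{\mathbf H}
\newcommand{\bR}{\mathbf R}
\newcommand{\bt}{\boldsymbol\tau}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cX}{\mathcal X}
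\newcommand{\cY}{\mathcal Y}
\newcommand{\cO}{\mathcal O}

\begin{document}

\title[Prandtl--Batchelor flows with large wall velocities]{Prandtl--Batchelor flows with large wall velocities in a periodic channel and in general domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider steady two-dimensional Navier--Stokes flows of viscosity $\ep^2$ driven by a tangential motion of the walls. In a periodic channel, for any two smooth wall velocities without zeros, we construct solutions that agree up to $O(\ep)$ with the Couette flow given by the Batchelor--Wood formula plus two Prandtl layers. The wall velocities may have either sign and arbitrarily large oscillation, whereas earlier results required them to be nearly constant. The same holds in an annulus and in a disk.

These are special cases of a theorem for arbitrary smooth bounded domains: every nondegenerate periodic Prandtl layer without reversed flow, attached to a flow of constant vorticity, is the leading term of a family of Navier--Stokes solutions. Nondegeneracy holds for generic wall velocities. It also holds when the wall velocity is close to a nonvanishing slip of constant vorticity, which proves a conjecture of Drivas, Iyer and Nguyen on the Feynman--Lagerstrom criterion. The proof combines a positivity estimate along streamlines, a decay estimate for the vorticity, and a blow-up argument at the scale of the layer.
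\end{abstract}

\maketitle

\section{Introduction}

A bounded region carries many steady Euler flows, and it is an old problem to decide which of them are limits of steady viscous flows. Prandtl \cite{P} and Batchelor \cite{B} predicted that the limit has constant vorticity where its streamlines are closed. Gui, Xie and Xu \cite{GXX} recently proved this for $C^2$ Euler flows that are locally strong limits in a bounded domain, with no hypothesis on the streamlines. Such arguments leave the constant undetermined. It is expected to be the value for which the Prandtl equation has a solution that is periodic along the wall. For a circular wall this is the Batchelor--Wood formula \cite{B,W}, and for a general wall it is the criterion of Feynman and Lagerstrom \cite{FL}.

The rigorous existence theory has so far been perturbative. Kim \cite{K} constructed the boundary layer in a disk for nearly constant wall velocity. Fei, Gao, Lin and Tao constructed the corresponding Navier--Stokes solutions in a disk \cite{FGLT1} and in an annulus \cite{FGLT2}. A wall at rest is treated in \cite{FPZ,PZZ} and Navier friction conditions in \cite{CWW}. The work closest to ours is that of Jia and Tao \cite{JT}, who treat a periodic channel whose walls move in opposite directions with nearly constant speeds. In all these papers the walls are straight or circular, and the leading Prandtl layer is small relative to the outer flow. For simply connected domains of general shape, Drivas, Iyer and Nguyen \cite{DIN} constructed a small periodic layer. They conjectured that it describes the inviscid limit, and they announced work on ellipses.

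Smallness enters the stability analysis in the following way. A positivity estimate, of the type introduced by Guo and Nguyen \cite{GN}, bounds tangential derivatives of the error by its viscous energy. The energy estimate goes in the opposite direction. The two can be closed against each other when the layer is small. In this paper we remove the smallness assumption and the restriction on the shape of the walls.

\subsection{Mathematical formulation and main results}
Let $\T=\R/2\pi\mathbb Z$, and let $\Omega$ be a bounded connected domain with smooth boundary $\Gamma$ in $\R^2$ or in $\T\times\R$. The components of $\Gamma$ are $\Gamma_1,\dots,\Gamma_J$. We write $(a,b)^\perp=(b,-a)$ and $\nabla^\perp\psi=(\psi_y,-\psi_x)$. Let $r$ be the distance to $\Gamma$. Near $\Gamma$, put $\bn=\nabla r$ and $\bt=\bn^\perp$, and let $s$ be the arc length of the nearest boundary point, increasing in the direction $\bt$. Given $U\in C^\infty(\Gamma)$, we study
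\begin{equation}\label{NS}
\begin{cases}
\bu^\ep\cdot\nabla\bu^\ep+\nabla p^\ep-\ep^2\Delta\bu^\ep=0,\quad \nabla\cdot\bu^\ep=0&\text{in }\Omega,\\
\bu^\ep=U\bt&\text{on }\Gamma.
\end{cases}
\end{equation}
The pressure is single-valued on $\Omega$, so in a channel it is periodic. The vorticity of $\bu^\ep=(u^\ep,v^\ep)$ is $\omega^\ep=u^\ep_y-v^\ep_x$. We denote by $\cS$ the class of smooth functions of $(s,Y)\in\Gamma\times[0,\infty)$ for which there is $\sigma>0$ such that every derivative, including the function itself, is $O(e^{-\sigma Y})$. We use the same letter for functions on a single component.

We begin with the channel $\Omega=\T\times(0,1)$ and the boundary conditions
\begin{equation}\label{bc}
\bu^\ep|_{y=0}=(U_0(x),0),\qquad \bu^\ep|_{y=1}=(U_1(x),0).
\end{equation}
If $U_0$ and $U_1$ have no zeros, the Batchelor--Wood formula selects
\begin{equation}\label{BW}
u_e(y)=A_0+(A_1-A_0)y,\qquad A_j=\operatorname{sgn}(U_j)\Big(\frac1{2\pi}\int_0^{2\pi}U_j^2\,dx\Big)^{1/2}.
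\end{equation}
The layer at the wall $y=j$ is a solution $u_p=u_{p,j}(x,Y)$ of
\begin{equation}\label{Prch}
(A_j+u_p)\p_xu_p-\Big(\int_0^Y\p_xu_p\,dY'\Big)\p_Yu_p=\p_Y^2u_p,\qquad u_p(x,0)=U_j(x)-A_j .
\end{equation}

\begin{theorem}\label{thm:channel}
Let $U_0,U_1\in C^\infty(\T)$ have no zeros. For $j=0,1$, problem \eqref{Prch} has exactly one solution $u_{p,j}\in\cS$ such that $A_j+u_{p,j}$ has no zeros. There are $\ep_0,c,C>0$ such that, for $0<\ep<\ep_0$, the system \eqref{NS} with the data \eqref{bc} has a smooth solution with the following properties.

\smallskip\noindent
\textup{(i) Velocity:}
\[
\Big\|u^\ep-u_e-u_{p,0}\Big(x,\frac y\ep\Big)-u_{p,1}\Big(x,\frac{1-y}\ep\Big)\Big\|_{L^\infty(\Omega)}+\|v^\ep\|_{L^\infty(\Omega)}\le C\ep .
\]
Unless $U_0$ and $U_1$ are both constant, $\|v^\ep\|_{L^\infty(\Omega)}\ge c\ep$.

\smallskip\noindent
\textup{(ii) Vorticity:} there are constants $a^\ep=A_1-A_0+O(\ep)$ such that $\|\omega^\ep-a^\ep\|_{C^m(\Omega')}=O(\ep^n)$ for all $m,n$ and all $\Omega'\Subset\Omega$.

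\smallskip\noindent
\textup{(iii) Local uniqueness:} no other solution lies within distance $c\ep^6$ of $\bu^\ep$ in $H^1(\Omega)$.
\end{theorem}

\begin{remark}
The main theorem of \cite{JT} concerns $U_0=-\beta+\delta g$ and $U_1=\alpha+\delta f$, with $\alpha,\beta>0$ and $\delta$ sufficiently small. It gives the upper bound in (i) and the interior estimate $\omega^\ep=A_1-A_0+O(\ep)$. Theorem \ref{thm:channel} covers every $\delta$ for which these two functions do not vanish, and it covers co-moving walls as well.
\end{remark}

We now turn to a general domain. Let $\cE$ be the space of functions $\psi$, modulo constants, such that $\Delta\psi$ is constant in $\Omega$ and $\psi$ is constant on each $\Gamma_j$. These are the stream functions of the impermeable flows of constant vorticity, and $\dim\cE=J$. We fix a norm $|\cdot|$ on $\cE$. For $Q\in C^\infty(\Gamma)$ and $P\in\cS$, put
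\[
\Phi[Q,P]=Q(s)Y+P(s,Y)-P(s,0).
\]
The Prandtl operator for the outer slip $Q$ and the inner stream function $\Phi$ is
\[
\mathcal P(Q,\Phi)=\Phi_Y\Phi_{sY}-\Phi_s\Phi_{YY}-\Phi_{YYY}-QQ_s .
\]

\begin{definition}\label{def}
A \emph{profile} with wall velocity $U$ is a pair $(\psi_0,P_0)\in\cE\times\cS$ such that $Q=\p_r\psi_0|_\Gamma$ and $\Phi=\Phi[Q,P_0]$ satisfy
\[
\mathcal P(Q,\Phi)=0,\qquad \Phi_Y(s,0)=U(s),\qquad \inf|\Phi_Y|>0 .
\]
Let $\cL(\dot Q,\dot\Phi)$ be the linearization of $\mathcal P$ at $(Q,\Phi)$. The profile is \emph{nondegenerate} if $(e,\dot P)=(0,0)$ is the only element of $\cE\times\cS$ for which $\dot Q=\p_re|_\Gamma$ and $\dot\Phi=\Phi[\dot Q,\dot P]$ satisfy $\cL(\dot Q,\dot\Phi)=0$ and $\dot\Phi_Y(s,0)=0$.
\end{definition}

The existence of a profile is the Feynman--Lagerstrom criterion for a layer without reversed flow. Below, $d>0$ is small and $\chi(r)$ is a smooth cutoff equal to $1$ for $r\le d$ and to $0$ for $r\ge2d$.

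\begin{theorem}\label{thm:general}
Let $(\psi_0,P_0)$ be a nondegenerate profile with wall velocity $U$. For all small $\ep$, the system \eqref{NS} has a smooth solution such that
\begin{equation}\label{vel}
\big\|\bu^\ep-\nabla^\perp\psi_0-\chi(r)\,\p_YP_0(s,r/\ep)\,\bt\big\|_{L^\infty(\Omega)}\le C\ep .
\end{equation}
Statements \textup{(ii)} and \textup{(iii)} of Theorem \ref{thm:channel} hold, with $a^\ep=\Delta\psi_0+O(\ep)$.
\end{theorem}

There is no assumption on the size of $P_0$ or on the interior streamlines of $\psi_0$. The next theorem verifies the hypothesis.

\begin{theorem}\label{thm:profiles}
\textup{(a)} Let $\Omega$ be the channel, a circular annulus or a disk, and let $U\in C^\infty(\Gamma)$ have no zeros. Then there is exactly one profile, and it is nondegenerate. On each $\Gamma_j$ the slip $Q$ is constant, has the sign of $U$, and satisfies $Q^2=|\Gamma_j|^{-1}\int_{\Gamma_j}U^2ds$.

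\textup{(b)} Let $\Omega$ be arbitrary, and let $\psi_*\in\cE$ be such that $Q_*=\p_r\psi_*|_\Gamma$ has no zeros. If $U$ is smooth and $\delta=\|U-Q_*\|_{H^1(\Gamma)}$ is small enough, there is a nondegenerate profile with
\[
|\psi_0-\psi_*|=O(\delta),\qquad \int_{\Gamma_j}Q\,(U^2-Q^2)\,ds=O(\delta^2)\quad(1\le j\le J).
\]

\textup{(c)} Let $\Omega$ be arbitrary. For $U$ in a residual subset of the nowhere vanishing functions in $C^\infty(\Gamma)$, every profile with wall velocity $U$ is nondegenerate.
\end{theorem}

Part (a) includes the counter-rotating annulus, which was left open in \cite{JT}. Part (b) has the following consequence.

\begin{corollary}\label{cor}
Let $\Omega\subset\R^2$ be simply connected, and let $\Delta\psi_*=1$ in $\Omega$ with $\psi_*=0$ on $\Gamma$. Put $Q_*=\p_r\psi_*|_\Gamma$ and $U=Q_*+\delta g$, where $g\in C^\infty(\Gamma)$ and $|\delta|$ is small. Then \eqref{NS} has solutions that converge to $a\nabla^\perp\psi_*$ in $L^2(\Omega)$ as $\ep\to0$, with $\omega^\ep=a+O(\ep)$ on compact subsets. Here $a>0$ is the vorticity of the profile in Theorem \ref{thm:profiles}\textup{(b)}, and
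\[
a^2=\frac{\int_\Gamma Q_*U^2\,ds}{\int_\Gamma Q_*^3\,ds}+O(\delta^2).
\]
\end{corollary}

\begin{remark}
In this setting the small periodic layer is unique by \cite[Theorem 3]{DIN}, so $a$ is the constant selected there. Corollary \ref{cor} thus proves \cite[Conjecture 1]{DIN} for smooth domains. It does so with strong convergence, and without the hypothesis of that conjecture that $\psi_*$ has a single critical point.
\end{remark}

\begin{remark}
We do not treat wall velocities with zeros, such as the walls at rest in \cite{FPZ,PZZ}. For large data in a general domain we do not claim that a profile exists. The uniqueness statement is only local, and its exponent is not optimized.
\end{remark}

\subsection{Main difficulties and ideas of the proof}\

\textbf{Step 1. The approximate solution.} In von Mises variables, the linearized Prandtl problem coupled to $\cE$ is Fredholm of index zero. Nondegeneracy therefore gives an expansion to any order. As in \cite{CWW,JT}, every outer term has constant vorticity. For straight and circular walls the Prandtl equation is a time-periodic porous medium equation, and we solve it for large data by a continuity argument.

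\textbf{Step 2. Linear stability.} We do not try to close the positivity and energy estimates against each other. We use them only to bound derivatives of the error by its $L^2$ norm, and this requires no smallness. The multiplier is the derivative of the stream function along the approximate streamlines, divided by the speed. It is a curved version of the quotient multipliers of \cite{GN,GI,GZ}; see also \cite{GZ2} for derivatives along non-shear flows.

Next we show that the vorticity of the error is almost constant outside the layer. Here we use weights that are constant on streamlines, an idea taken from the interior estimate of \cite{JT}. We add a second multiplier, the primitive of the vorticity along streamlines. It produces a decay estimate of Saint-Venant type that is valid down to distance $O(\ep)$ from the wall.

The error is then controlled by an element of $\cE$ and by its own size in a strip of width $O(\ep)$. As in \cite{JT}, we conclude by contradiction. Our limit is taken at the scale of the layer, and it is an element of the kernel in Definition \ref{def}.

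\textbf{Step 3. The nonlinear problem.} The linear inverse loses a fixed power of $\ep$. An approximation of sufficiently high order compensates for this, and the contraction principle applies.

\subsection{Organization of the paper}
Section \ref{sec:approx} constructs the approximate solutions and proves parts (a) and (b) of Theorem \ref{thm:profiles}. Section \ref{sec:linear} contains the linear estimates. Section \ref{sec:nonlinear} solves the error equation and proves Theorems \ref{thm:channel} and \ref{thm:general} and Corollary \ref{cor}. The Appendix proves Theorem \ref{thm:profiles}(c).

\section{Construction of approximate solutions}\label{sec:approx}

We call $\{r\le2d\}$ the collar. There $dx\,dy=h\,ds\,dr$, with $h=1-\kappa(s)r$ and $\kappa$ the curvature of $\Gamma$, and
\[
\{f,g\}:=\nabla^\perp f\cdot\nabla g=h^{-1}(f_rg_s-f_sg_r),\qquad \Delta f=h^{-1}\big[(hf_r)_r+(h^{-1}f_s)_s\big].
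\]
The substitution $(s,\psi)\mapsto(-s,-\psi)$ preserves the Navier--Stokes and Prandtl equations and reverses the signs of $U$, $Q$ and $\Phi_Y$. We make it near each $\Gamma_j$ on which $U<0$. Thus \emph{in all local computations $U$, $Q$ and $\Phi_Y$ are positive}, and the corresponding sign is understood in formulas such as $Q=\p_r\psi_0|_\Gamma$.

Let $V=\{\theta\in H^2(\Omega):\nabla\theta=0\text{ on }\Gamma\}$. The fields $\nabla^\perp\theta$ with $\theta\in V$ are exactly the solenoidal fields in $H^1_0(\Omega)$. In the collar, $\theta_\Gamma$ denotes the constant value of $\theta$ on the adjacent wall. These constants may differ from wall to wall, which is how the single-valued pressure enters. If $\bv=\nabla^\perp\psi$ is smooth, $a\in\R$ and $\theta\in V$, then
\begin{equation}\label{weak}
\int_\Omega(\bv\cdot\nabla\bv-\ep^2\Delta\bv)\cdot\nabla^\perp\theta=\int_\Omega(\Delta\psi-a)\big(\ep^2\Delta\theta+\{\psi,\theta\}\big).
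\end{equation}
Indeed, $\bv\cdot\nabla\bv=\frac12\nabla|\bv|^2-\Delta\psi\,\nabla\psi$, and $\int\Delta\theta=\int\{\psi,\theta\}=0$.

\subsection{Euler expansions}
Away from the walls we take
\[
\Psi_e=\sum_{k\ge0}\ep^k\psi_k,\qquad \Delta\psi_k=\text{constant},\qquad Q_k=\p_r\psi_k|_\Gamma .
\]
By \eqref{weak}, every truncation of $\nabla^\perp\Psi_e$ solves the interior equations exactly. We will use the following fact.

\begin{lemma}\label{lem:hopf}
If $e\in\cE$ and $\p_re$ has a zero on every $\Gamma_j$, then $e=0$ in $\cE$.
\end{lemma}

\begin{proof}
We may assume $\Delta e\ge0$. Then $e$ attains its maximum at every point of some $\Gamma_j$. By Hopf's lemma, $\p_re$ has no zero on this component unless $e$ is constant.
\end{proof}

\subsection{Prandtl expansions}
Given a profile, we look for
\begin{equation}\label{ansatz}
\Psi=\Psi_e+\ep\chi(r)P(s,r/\ep),\qquad P=\sum_{k\ge0}\ep^kP_k,\qquad P_k\in\cS .
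\end{equation}
Put $w=\Delta(\Psi-\Psi_e)$. The residual in the vorticity equation is $\mathcal R=\{\Psi,w\}-\ep^2\Delta w$. The boundary conditions hold order by order if, for $k\ge1$,
\begin{equation}\label{match}
\psi_k+P_{k-1}(\cdot,0)\text{ is locally constant on }\Gamma,\qquad Q_k+\p_YP_k(\cdot,0)=0 .
\end{equation}
Use the first of these conditions and expand $\psi_k$ and $h$ in powers of $r=\ep Y$. Up to an additive constant near each wall, this gives
\[
\Psi\sim\ep\sum_k\ep^k\big(\Phi[Q_k,P_k]+T_k\big),\qquad \ep w\sim\sum_k\ep^k\big(\p_Y^2P_k+w_k\big),
\]
where $T_0=w_0=0$ and $T_k=\sum_{i=2}^{k+1}\frac{Y^i}{i!}\p_r^i\psi_{k+1-i}|_\Gamma$. The function $w_k\in\cS$ depends only on $P_0,\dots,P_{k-1}$. Since $\p_Y\mathcal P(Q,\Phi)=\Phi_Y\Phi_{sYY}-\Phi_s\Phi_{YYY}-\Phi_{YYYY}$, we obtain $\ep\mathcal R\sim\sum\ep^k\mathcal R_k$ with $\mathcal R_0=\p_Y\mathcal P(Q,\Phi)=0$ and
\begin{equation}\label{Rk}
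\mathcal R_k=\p_Y\cL\big(Q_k,\Phi[Q_k,P_k]\big)+g_k\qquad(k\ge1).
\end{equation}
Here $g_k$ depends only on the $(\psi_i,P_i)$ with $i<k$. Each of its terms is a derivative of some $P_i$ times a function with polynomially bounded derivatives, so $g_k\in\cS$. Note also that $\cL(\dot Q,\Phi[\dot Q,\dot P])\in\cS$ for all $\dot Q\in C^\infty(\Gamma)$ and $\dot P\in\cS$.

\subsection{Solvability of the Prandtl equations}
In this subsection, \emph{local estimates} means the $L^p$, De Giorgi--Nash and Schauder estimates \cite{LSU} for uniformly parabolic equations with time variable $s$. They are applied on strips $\Gamma\times(n,n+1)$, and up to the boundary when $n=0$.

\subsubsection{Von Mises variables}
Put $t=\Phi(s,Y)$, $\bar u=\Phi_Y$ and $W=(\bar u^2-Q^2)/2$. The change of variables $(s,Y)\mapsto(s,t)$ and its inverse preserve $\cS$, and $\mathcal P(Q,\Phi)=W_s-\bar uW_{tt}$. Profiles therefore correspond to pairs $(\psi_0,W)\in\cE\times\cS$ with $Q>0$, $\inf(Q^2+2W)>0$ and
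\begin{equation}\label{F}
\cF(\psi_0,W):=\Big(W_s-\sqrt{Q^2+2W}\,W_{tt},\ W|_{t=0}+\tfrac12Q^2\Big)=\big(0,\tfrac12U^2\big).
\end{equation}
A variation $(\dot Q,\dot\Phi)$ of a profile changes $W$, at fixed $t$, by
\begin{equation}\label{z}
z=\bar u\dot\Phi_Y-\bar u_Y\dot\Phi-Q\dot Q .
\end{equation}
Differentiating the identity $\mathcal P=W_s-\bar uW_{tt}$ gives, in the variables $(s,t)$,
\begin{equation}\label{Lz}
\cL(\dot Q,\dot\Phi)=z_s-\bar uz_{tt}-\mu\,(z+Q\dot Q),\qquad \mu=W_{tt}/\bar u\in\cS .
\end{equation}
This is an identity between differential operators with smooth coefficients, so it also holds for distributions. If $\dot\Phi(s,0)=0$, then $\dot\Phi=\bar u\int_0^Y(z+Q\dot Q)\bar u^{-2}dY'$ and $z|_{t=0}+Q\dot Q=U\dot\Phi_Y(s,0)$. In particular, $z\in\cS$ if and only if $\dot\Phi=\Phi[\dot Q,\dot P]$ for some $\dot P\in\cS$.

For $\sigma>0$, define Hilbert spaces over $\Gamma\times(0,\infty)$ by
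\[
\cX=\{z:\ e^{\sigma t}(z,z_s,z_{tt})\in L^2\},\qquad \cY=e^{-\sigma t}L^2\times H^{3/4}(\Gamma).
\]
Elements of $\cX$ are bounded and uniformly H\"older continuous. Hence $\cF$ is a smooth map into $\cY$ on the open set
\[
\cO=\Big\{(\psi_0,W)\in\cE\times\cX:\ Q>0,\ \ \inf(Q^2+2W)>0,\ \ \sigma^2\int_{\Gamma_j}Q\,ds<\pi\text{ for all }j\Big\}.
\]
Every profile lies in $\cO$ for all small $\sigma$. Conversely, let $(\psi_0,W)\in\cO$ solve \eqref{F} with $U$ smooth. Local estimates first give bounds on all derivatives of $W$. Applied to the linear equation $W_s=\bar uW_{tt}$, they then give $W\in\cS$. So $(\psi_0,W)$ is a profile.

\subsubsection{The linearized problem}

\begin{lemma}\label{lem:fredholm}
Let $(\psi_0,W)\in\cO$ be a profile.

\textup{(i)} $D\cF(\psi_0,W):\cE\times\cX\to\cY$ is Fredholm of index zero.

\textup{(ii)} Let $z\in L^2(\Gamma\times(0,\infty))$ be of class $H^1$ on bounded sets, with smooth trace at $t=0$. If $z_s-\bar uz_{tt}-\mu z\in\cS\cap e^{-\sigma t}L^2$, then $z\in\cS\cap\cX$.

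\textup{(iii)} The profile is nondegenerate if and only if $D\cF(\psi_0,W)$ is invertible. In that case, for all $f\in\cS$ and $g\in C^\infty(\Gamma)$ there is $(e,\dot P)\in\cE\times\cS$ such that $\dot Q=\p_re|_\Gamma$ and $\dot\Phi=\Phi[\dot Q,\dot P]$ satisfy
\[
\cL(\dot Q,\dot\Phi)=f,\qquad\dot\Phi_Y(s,0)=g .
\]
\end{lemma}

\begin{proof}
For $0\le\lambda\le1$, define $\mathcal A_\lambda:\cX\to\cY$ by
\[
\mathcal A_\lambda z=\big(z_s-(\lambda\bar u+(1-\lambda)Q)z_{tt}-\lambda\mu z,\ z|_{t=0}\big).
\]
On $\Gamma_j$ use the variable $\int Q\,ds$, which has period $L_j=\int_{\Gamma_j}Q\,ds$. After division by $Q$, Fourier series reduce $\mathcal A_0$ to the operators $ik-\p_t^2$ with $k\in(2\pi/L_j)\mathbb Z$. If $k\ne0$, then $\operatorname{Re}\sqrt{ik}\ge(\pi/L_j)^{1/2}>\sigma$. The Dirichlet problem then has a unique $L^2$ solution, which satisfies the usual maximal regularity bound in the weighted spaces, uniformly in $k$. If $k=0$, the equation $-z''=f$ has the unique $L^2$ solution $-\int_t^\infty(t'-t)f(t')\,dt'$, and its trace cannot be prescribed. So $\mathcal A_0$ is injective, with closed range of codimension $J$.

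For large $T$, the coefficients of $\mathcal A_\lambda$ are close to those of $\mathcal A_0$ on $\{t>T\}$. Apply the estimate for $\mathcal A_0$ to $z$ cut off to this region, and local estimates to the rest. This gives
\[
\|z\|_\cX\le C\big(\|\mathcal A_\lambda z\|_\cY+\|z\|_{L^2(t<T+2)}\big).
\]
The last term is compact, so every $\mathcal A_\lambda$ is semi-Fredholm. By homotopy invariance, $\mathcal A_1$ has index $-J$. Since $D\cF$ restricts to $\mathcal A_1$ on $\cX$ and $\dim\cE=J$, we get (i).

In (ii), local estimates show that $z$ is smooth with bounded derivatives. Since $\bar u-Q$ and $\mu$ lie in $e^{-\sigma t}L^2$, so does $z_s-Qz_{tt}$. Each Fourier mode of $z$ is the unique $L^2$ solution described above, so $z\in\cX$. Local estimates then give $z\in\cS$.

By (ii) and \eqref{Lz}, the kernel of $D\cF$ is the kernel in Definition \ref{def}. With (i), this proves the equivalence in (iii). Given $f$ and $g$, decrease $\sigma$ so that $f\in e^{-\sigma t}L^2$, solve $D\cF(e,z)=(f,Ug)$, and apply (ii).
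\end{proof}

\subsubsection{Large data for straight and circular walls}

\begin{proof}[Proof of Theorem \ref{thm:profiles}\textup{(a)}]
By uniqueness for the Dirichlet problem, the elements of $\cE$ share the translation or rotation symmetry of $\Omega$. So $\p_re$ is constant on each $\Gamma_j$. By Lemma \ref{lem:hopf}, the map $e\mapsto(\p_re|_{\Gamma_j})_j$ is a bijection from $\cE$ onto $\R^J$. We may therefore work on one component, with $Q$ an unknown positive constant. The equation becomes
\begin{equation}\label{PME}
\bar u_s=W_{tt}=(\bar u\bar u_t)_t .
\end{equation}
Write $\oint$ for the integral in $s$, and $\p_s^{-1}$ for the primitive with mean zero. By \eqref{PME}, $\oint W$ is affine in $t$, so it vanishes. At $t=0$ this says that $Q^2$ is the mean of $U^2$.

\emph{Uniqueness and nondegeneracy.} Suppose that $z\in\cS$ satisfies
\begin{equation}\label{diff}
\big((z+b)/m\big)_s=z_{tt},\qquad z|_{t=0}=-b,
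\end{equation}
where $b$ is a constant and $m$ is smooth and bounded between positive constants. As before, $\oint z=0$ for all $t$, and hence $b=0$. Let $Z=\p_s^{-1}z$. Then $z/m-Z_{tt}$ depends only on $t$, and $Z|_{t=0}=0$. Therefore
\[
\iint z^2/m=\iint Z_sZ_{tt}=-\iint Z_{st}Z_t=0,
\]
and $z=0$. The difference of two profiles satisfies \eqref{diff} with $b=0$ and $m=(\bar u_1+\bar u_2)/2$. By \eqref{Lz} and $\mu=\bar u_s/\bar u$, an element of the kernel satisfies \eqref{diff} with $b=Q\dot Q$ and $m=\bar u$. So the profile is unique and nondegenerate.

\emph{A priori bounds.} Since $\min U\le Q\le\max U$, the maximum principle gives $\min U\le\bar u\le\max U$. Local estimates for \eqref{PME} then bound all derivatives of $\bar u$ in terms of $\min U$ and the $C^k$ norms of $U$. Now let $Z=\p_s^{-1}W$, so that $\bar u-Z_{tt}$ depends only on $t$, and set
\[
M(t)=-\oint\big[(\bar u-Q)W_t+WZ_t\big].
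\]
We have $\oint(\bar u-Q)\bar u_s=\oint W_tZ_t=\oint W=0$. Hence
\[
-M'=\oint\big[\bar u_tW_t+(\bar u-Q)W\big]=\oint\Big[\frac{W_t^2}{\bar u}+\frac{2W^2}{\bar u+Q}\Big]\ge c\oint(W_t^2+W^2)\ge c'|M| .
\]
Since $M\to0$ at infinity, it follows that $0\le M(t)\le M(0)e^{-c't}$, and so $\int_t^\infty\oint W^2\le Ce^{-c't}$. By local estimates, every derivative of $W$ is $O(e^{-c't/2})$. All constants depend only on $\min U$ and the $C^k$ norms of $U$.

\emph{Existence.} Consider the set of $\lambda\in[0,1]$ for which the wall velocity $1-\lambda+\lambda U$ has a profile. It contains $0$, with $W=0$. It is open by nondegeneracy, Lemma \ref{lem:fredholm} and the inverse function theorem. It is closed by the a priori bounds and the Arzel\`a--Ascoli theorem. So it contains $1$.
\end{proof}

\subsubsection{Small layers in general domains}

\begin{proof}[Proof of Theorem \ref{thm:profiles}\textup{(b)}]
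The pair $(\psi_*,0)$ is a profile with wall velocity $Q_*$. An element $(e,z)$ of its kernel satisfies $z_s=Q_*z_{tt}$ and $z|_{t=0}=-Q_*\p_re$. On each $\Gamma_j$, the function $\oint Q_*z$ is affine in $t$, so it vanishes. Hence $\int_{\Gamma_j}Q_*^2\,\p_re\,ds=0$ for all $j$. Lemma \ref{lem:hopf} gives $e=0$, and then $z=0$ because $\mathcal A_0$ is injective.

The inverse function theorem now gives a solution of \eqref{F} with $|\psi_0-\psi_*|+\|W\|_\cX\le C\delta$, at which $D\cF$ is invertible. It is a nondegenerate profile. Finally, $\oint\bar uW_{tt}=\oint W_s=0$ and $|Q-\bar u|\le C|W|$, so
\[
\frac12\oint Q(U^2-Q^2)=\int_0^\infty t\oint QW_{tt}\,dt=\int_0^\infty t\oint(Q-\bar u)W_{tt}\,dt=O(\delta^2).\qedhere
\]
\end{proof}

\subsection{Approximate solution}
From now on we fix a nondegenerate profile. We write $\rho=e^{-\sigma r/\ep}$, where $\sigma>0$ is independent of $\ep$ and may be decreased finitely many times. In this way powers of $r/\ep$ are absorbed into $\rho$; for example, $\ep^{-1}\rho\le C/r$. We also fix $\xi\in C_c^\infty([0,1))$ with $\xi=1$ near $0$.

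\begin{proposition}\label{prop:approx}
For each $K\ge1$ there is a function $\Psi$ of the form \eqref{ansatz}, with sums over $0\le k\le K$, such that $\bu^a=\nabla^\perp\Psi$ equals $U\bt$ on $\Gamma$ and
\[
\bu^a\cdot\nabla\bu^a+\nabla p^a-\ep^2\Delta\bu^a=\bR,\qquad \|\bR\|_{H^m}\le C_m\ep^{K-m}\quad(m\ge0).
\]
The terms of order $k<K$ do not depend on $K$.
\end{proposition}

\begin{proof}
Suppose that the terms of order less than $k$ are known. Let $\psi_k^\circ$ be the harmonic function with boundary value $-P_{k-1}(\cdot,0)$, and look for $\psi_k=\psi_k^\circ+e$ with $e\in\cE$. By linearity and Lemma \ref{lem:fredholm}(iii), we can choose $e$ and $P_k\in\cS$ such that
\[
\cL\big(Q_k,\Phi[Q_k,P_k]\big)=\int_Y^\infty g_k\,dY',\qquad Q_k+\p_YP_k(\cdot,0)=0 .
\]
Then \eqref{match} holds and $\mathcal R_k=0$. We stop at $k=K$ and replace $P_K$ by $P_K-P_K(s,0)\xi(Y)$. Now $\Psi$ is locally constant on $\Gamma$, $\Psi_r=U$ there, and $\mathcal R_k=0$ for $k<K$.

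The residual $\mathcal R$ is supported in the collar. Each of its terms contains a derivative of $w$, and the terms created by $\chi$ are exponentially small. Taylor's formula therefore gives $|\nabla^m\mathcal R|\le C_m\ep^{K-1-m}\rho$. For $\theta\in V$,
\[
\int w\big(\ep^2\Delta\theta+\{\Psi,\theta\}\big)=-\int(\theta-\theta_\Gamma)\mathcal R=\int\bR\cdot\nabla^\perp\theta,\qquad \bR:=-\frac{\bt}{h}\int_r^{2d}h\,\mathcal R\,dr',
\]
where $\bR$ is extended by zero outside the collar. This field satisfies the stated bounds. By \eqref{weak} and de Rham's theorem, there is a single-valued $p^a$.
\end{proof}

We have $\Psi_r=\bar u(s,r/\ep)+O(r+\ep)$. We fix $d$ so small that $\Psi_r\ge c>0$ in the collar for small $\ep$, and that $\{r>d\}$ is a smooth connected domain. In the collar put
\[
q=|\bu^a|,\qquad X=\bu^a/q,\qquad N=\nabla\Psi/q .
\]
We identify vector fields with derivations, and write $X=X^s\p_s+X^r\p_r$.

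\begin{lemma}\label{lem:geom}
Outside the collar, $w=0$ and $|\nabla\bu^a|\le C$. In the collar, $q$ and $X^s$ are bounded between positive constants, and
\begin{gather*}
|X^r|\le Cr,\qquad |\nabla X|+|Xq|\le C,\qquad |\nabla^2X|+|\nabla q|\le C(1+\ep^{-1}\rho),\qquad|\nabla^2q|\le C(1+\ep^{-2}\rho),\\
|w_s|+|Xw|\le C\ep^{-1}\rho,\qquad|\nabla w|\le C\ep^{-2}\rho,\qquad Nw=\Delta q-q|\nabla X|^2 .
\end{gather*}
\end{lemma}

\begin{proof}
By \eqref{ansatz}, $|\p_s^i\p_r^k(\Psi-\Psi_e)|\le C\ep^{1-k}\rho$, while all derivatives of $\Psi_e$ are bounded. Since $\Psi$ is locally constant on $\Gamma$, also $|\p_s^i\Psi|\le Cr$ for $i\ge1$. Hence $\beta=-\Psi_s/(h\Psi_r)$ satisfies
\[
|\beta|\le Cr,\qquad|\nabla\beta|\le C,\qquad|\nabla^2\beta|\le C(1+\ep^{-1}\rho).
\]
The inequalities follow from $X=(1+\beta^2)^{-1/2}(\bt+\beta\bn)$ and $q=(1+\beta^2)^{1/2}\Psi_r$. Finally, $\nabla w=\Delta\nabla\Psi=\Delta(qN)$. Take the scalar product with $N$ and use $|N|=1$ and $X=N^\perp$ to get the last identity.
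\end{proof}

\section{Linear stability estimates of the error equations}\label{sec:linear}

In this section $K$ is fixed, $\ep$ is small, and $\|\cdot\|$ is the norm of $L^2(\Omega)$. A subscript such as $\|\cdot\|_{r<d}$ restricts the domain of integration. Constants are independent of $\ep$. We often use Hardy's inequality $\|g/r\|\le C\|\nabla g\|$ for $g\in H_0^1(\Omega)$, and its version for $\theta-\theta_\Gamma$ in the collar.

\subsection{Error equation}
The error $\bu=\bu^\ep-\bu^a$ must solve
\begin{equation}\label{lin}
\bu^a\cdot\nabla\bu+\bu\cdot\nabla\bu^a+\nabla p-\ep^2\Delta\bu=\bF,\qquad\nabla\cdot\bu=0,\qquad\bu|_\Gamma=0,
\end{equation}
with $\bF=-\bR-\bu\cdot\nabla\bu$. Write $\bu=\nabla^\perp\phi$ with $\phi\in V$. Linearizing \eqref{weak}, we see that \eqref{lin} is equivalent to
\begin{equation}\label{B}
B(\phi,\theta):=\int\Delta\phi\,\big(\ep^2\Delta\theta+\bu^a\cdot\nabla\theta\big)-\int(\theta-\theta_\Gamma)\{\phi,w\}=\int\bF\cdot\nabla^\perp\theta\qquad(\theta\in V).
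\end{equation}

\subsection{Linear stability estimate}

\begin{proposition}\label{prop:linear}
For all small $\ep$ and all $\bF\in L^2(\Omega)$, problem \eqref{lin} has a unique solution $\bu\in H^2(\Omega)$, and
\[
\|\bu\|_{H^1}+\ep^2\|\bu\|_{H^2}\le C\ep^{-4}\|\bF\| .
\]
\end{proposition}

Until the end of the proof, $\bF$ and $\phi$ are smooth and satisfy \eqref{B}. We first split off a flow of constant vorticity. Let $e\in\cE$ be defined by $e=\phi$ on $\Gamma$ and by the requirement that $\Delta e$ be the mean of $\Delta\phi$ over $\{r>d\}$. Put
\[
\tilde e=e-r\,\xi(r/\ep)\,\p_re(s,0),\qquad \varphi=\phi-\tilde e,\qquad \omega=\Delta\varphi,\qquad f=\chi X\varphi .
\]
Then $\tilde e\in V$ and $\varphi\in H^2_0(\Omega)$, and $\omega$ has mean zero over $\{r>d\}$. Since $X$ is tangent to $\Gamma$, also $f\in H_0^2(\Omega)$. We will estimate
\[
I_0=\|\nabla\varphi\|,\qquad I_1=\|\nabla f\|,\qquad I_2=\ep\|\nabla^2\varphi\|=\ep\|\omega\|,\qquad I=I_0+I_1+I_2 .
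\]

The function $g=\Delta\tilde e-\Delta e$ is supported in $\{r\le\ep\}$ and satisfies $|\p_s^i\p_r^kg|\le C\ep^{-1-k}|e|$. Moreover $|\tilde e_r|\le C|e|$ and $|\tilde e_s|\le Cr|e|$. The constant $\Delta e$ does not contribute to the first integral in \eqref{B}. Hence, by Lemma \ref{lem:geom},
\begin{equation}\label{ke}
B(\tilde e,\theta)=\int(\theta-\theta_\Gamma)k_e,\qquad k_e=\ep^2\Delta g-\bu^a\cdot\nabla g-\{\tilde e,w\},\qquad |k_e|\le C\ep^{-1}\rho\,|e| .
\end{equation}
Since $\|\rho\|\le C\ep^{1/2}$, Hardy's inequality gives
\begin{equation}\label{G}
|B(\varphi,\theta)|\le CG\|\nabla\theta\|\quad(\theta\in V),\qquad G:=\|\bF\|+\ep^{1/2}|e| .
\end{equation}
We also record that, in the collar,
\begin{equation}\label{bracket}
\{\varphi,w\}=N\varphi\,Xw-X\varphi\,Nw .
\end{equation}

\subsubsection{Wall positivity estimate}

\begin{lemma}\label{lem:pos}
We have $I_1\le C(I_0+I_2+G)$.
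\end{lemma}

\begin{proof}
Take $\theta=\chi f/q\in H_0^2(\Omega)$. Since $|\nabla q|\le C/r$, we have $\|\nabla\theta\|\le CI_1$. By \eqref{bracket},
\begin{equation}\label{postest}
B(\varphi,\theta)=\ep^2\int\omega\,\Delta\theta-\int\chi f\,X\omega+\int\frac{Nw}{q}f^2-\int\frac{\chi f}{q}\,N\varphi\,Xw .
\end{equation}
Since $|Xw|\le C/r$, the last term is $O(I_0I_1)$.

\emph{The convective terms.} With summation over Cartesian indices,
\begin{equation}\label{comm}
\Delta X\varphi-X\omega=2\,\p_iX_j\,\p_{ij}\varphi+\Delta X_j\,\p_j\varphi=2\,\p_i(\p_iX_j\,\p_j\varphi)-\Delta X_j\,\p_j\varphi .
\end{equation}
We have $|\nabla X|\le C$ and $|\Delta X|\le C/r$. The last expression in \eqref{comm}, integrated against $\chi f$, is therefore $O(I_0I_1)$. Also
\[
-\int\chi^2X\varphi\,\Delta X\varphi=\|\nabla f\|^2-\int|\nabla\chi|^2(X\varphi)^2 .
\]
By Lemma \ref{lem:geom}, $Nw=\Delta q+O(1)$. So the second and third terms of \eqref{postest} add up to
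\[
\int\Big(|\nabla f|^2+\frac{\Delta q}{q}f^2\Big)+O(I_0I)=\int q^2\Big|\nabla\frac fq\Big|^2+O(I_0I).
\]
Hardy's inequality for $f/q$, together with $|\nabla q|\le C/r$, gives $I_1\le C\|\nabla(f/q)\|$. Thus the last integral is at least $cI_1^2$, whatever the size of the layer.

\emph{The diffusion term.} Put $m=\chi^2/q$, so that $\theta=mX\varphi$. By Lemma \ref{lem:geom},
\[
|\nabla m|\le C\ep^{-1}\chi,\qquad|\Delta m|\le C\ep^{-1}(1+\chi/r).
\]
With the first form of \eqref{comm}, this yields
\[
|\Delta\theta-mX\omega|\le C|\nabla^2\varphi|+C\ep^{-1}\big(|\nabla\varphi|+|\nabla f|+|f|/r\big).
\]
The field $mX$ is tangent to $\Gamma$, and $\nabla\cdot(mX)=qX(\chi^2q^{-2})$ is bounded. Hence $|\int m\,\omega X\omega|\le C\|\omega\|^2$, and the first term of \eqref{postest} is $O(I_2I)$.

Together with \eqref{G}, we obtain $I_1^2\le C(I_0+I_2+G)I$, which proves the lemma.
\end{proof}

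\subsubsection{Energy estimate}

\begin{lemma}\label{lem:energy}
We have $I\le C(I_0+G)$.
\end{lemma}

\begin{proof}
Since $\int\varphi\{\varphi,w\}=0$, integration by parts gives
\[
B(\varphi,\varphi)=I_2^2-\int\p_iu^a_j\,\p_i\varphi\,\p_j\varphi .
\]
In the collar $\bu^a=qX$, so the integrand equals $(\nabla q\cdot\nabla\varphi)X\varphi+O(|\nabla\varphi|^2)$. Everywhere it is therefore bounded by $C|\nabla\varphi|(|\nabla\varphi|+|f|/r)$. Hence $I_2^2\le CI_0(I_0+I_1+G)$. Insert Lemma \ref{lem:pos} and use Young's inequality.
\end{proof}

\subsubsection{Interior vorticity estimate}
Put $G_1=\ep^{1/2}|e|+\ep^{-3}\|\bF\|$.

\begin{lemma}\label{lem:decay}
There is $R_1\ge1$ such that $\|r^3\nabla\omega\|_{r>R_1\ep}\le C\ep\,(I+G_1)$.
\end{lemma}

\begin{proof}
Let $k=\{\varphi,w\}-k_e$. By \eqref{B} and \eqref{ke},
\begin{equation}\label{vort}
\ep^2\int\nabla\omega\cdot\nabla\theta-\int\omega\,\bu^a\cdot\nabla\theta=\int\bH\cdot\nabla\theta,\qquad \bH=\bF^\perp-\frac{\bn}{h}\int_r^{2d}hk\,dr',
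\end{equation}
where the last term is extended by zero outside the collar. By density, this holds for all Lipschitz $\theta$ that are constant near each $\Gamma_j$. By \eqref{ke}, \eqref{bracket} and Lemma \ref{lem:geom},
\[
|k|\le C\ep^{-1}\rho\,\big(|e|+|\nabla\varphi|+|f|/r\big).
\]
The Hardy inequality $\|r^3\int_r^\infty g\|_{L^2(0,\infty)}\le\frac27\|r^4g\|_{L^2(0,\infty)}$ then gives
\begin{equation}\label{H}
\|r^3\bH\|\le C\|\bF\|+C\|r^4k\|\le C\ep^3(I+G_1).
\end{equation}

In the collar we use the coordinates $(s,\ell)$, where $\ell=\Psi-\Psi_\Gamma$. They are uniformly bi-Lipschitz, $\ell$ is comparable to $r$, and
\[
(\bu^a\cdot\nabla\theta)\,dx\,dy=\theta_s\,ds\,d\ell .
\]
Fix $\ell_0>0$, independent of $\ep$, such that $\{\ell\le2\ell_0\}\subset\{r<d\}$. Let $\langle\omega\rangle(\ell)$ be the mean of $\omega$ with respect to $s$ on a streamline, and put $\tilde\omega=\omega-\langle\omega\rangle$. Let $\lambda$ be a smooth function with values in $[0,1]$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. For $R\ge1$ and $2R\ep\le\ell_0$, define
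\[
\gamma=\lambda\Big(\frac\ell{R\ep}\Big)\min(\ell,\ell_0)^3,\qquad \eta=\lambda\Big(\frac\ell{R\ep}\Big)\Big(1-\lambda\Big(\frac\ell{\ell_0}\Big)\Big)\ell^2 .
\]
Extend them by $\gamma=\ell_0^3$ and $\eta=0$ to the rest of $\Omega$. Set
\[
M_1=\|\gamma\nabla\omega\|,\qquad M_2=\|\eta\tilde\omega\|,\qquad M_3=(R\ep)^2\|\omega\|+\ep^{-2}\|\gamma\bH\| .
\]
Primes denote derivatives in $\ell$. With constants independent of $R$, we have
\begin{equation}\label{weights}
\eta\le\frac{C\gamma}{R\ep},\qquad \|\gamma'\tilde\omega\|\le C(M_2+M_3),\qquad \|\eta'\tilde\omega\|\le\frac{C}{R\ep}(M_1+M_2+M_3).
\end{equation}
Indeed, the contributions of $\{\ell\le2R\ep\}$ to the last two norms are bounded using $\|\omega\|$. On $\{2R\ep<\ell<\ell_0\}$ we have $\gamma'=3\eta$ and $\eta'=2\eta/\ell$. On $\{\ell_0<\ell<2\ell_0\}$ we have $\gamma'=0$, and we use Poincar\'e's inequality in $s$.

\emph{First multiplier.} Let
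\[
\theta=\gamma^2\omega+\int_\ell^{\ell_0}(\gamma^2)'\langle\omega\rangle\,d\ell'\quad\text{on }\{\ell<\ell_0\},\qquad\theta=\gamma^2\omega\quad\text{elsewhere}.
\]
This function is constant near each wall, and $\nabla\theta=\gamma^2\nabla\omega+2\gamma\gamma'\tilde\omega\nabla\ell$. Since $\bu^a\cdot\nabla\ell=0$, the transport term in \eqref{vort} is $-\frac12\int\bu^a\cdot\nabla(\gamma^2\omega^2)=0$. Therefore
\[
M_1^2\le CM_1\|\gamma'\tilde\omega\|+CM_3\big(M_1+\|\gamma'\tilde\omega\|\big),
\]
and by \eqref{weights},
\begin{equation}\label{M1}
M_1\le C(M_2+M_3).
\end{equation}

\emph{Second multiplier.} Let $\theta=\eta^2\zeta$, where $\zeta=\p_s^{-1}\tilde\omega$ is the primitive with mean zero on each streamline. Then
\[
\int\omega\,\bu^a\cdot\nabla\theta=\iint\eta^2\tilde\omega^2\,ds\,d\ell\ge cM_2^2 .
\]
We have $\zeta_s=\tilde\omega$ and $\zeta_\ell=\p_s^{-1}\tilde\omega_\ell$. So Poincar\'e's inequality in $s$ gives $\|\eta\nabla\zeta\|\le C\|\eta\nabla\omega\|$ and $\|\eta'\zeta\|\le C\|\eta'\tilde\omega\|$. By \eqref{vort} and \eqref{weights},
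\[
M_2^2\le C\big(\ep^2\|\eta\nabla\omega\|+\|\eta\bH\|\big)\big(\|\eta\nabla\omega\|+\|\eta'\tilde\omega\|\big)\le\frac C{R^2}(M_1+M_2+M_3)^2 .
\]

Insert \eqref{M1} and fix $R$ large. Then $M_2\le M_3$, and so $M_1\le CM_3$. Since $\gamma\le Cr^3$, the bound \eqref{H} gives $M_3\le C\ep(I+G_1)$. Finally, $\gamma\ge cr^3$ on $\{r>R_1\ep\}$ for a suitable $R_1$.
\end{proof}

\subsubsection{$L^2$ estimate}
We first reduce the estimate to a strip of width $O(\ep)$.

\begin{lemma}\label{lem:strip}
There is $R_2\ge1$ such that $I\le C\big(\|\varphi_r\|_{r<R_2\ep}+G_1\big)$.
\end{lemma}

\begin{proof}
Let $R\ge R_1$ and $R\ep<d$. For a function $g(r)$, integration by parts gives
\[
\int_{R\ep}^dr^2g^2\,dr\le\frac23d^3g(d)^2+\frac49\int_{R\ep}^dr^4(g')^2\,dr .
\]
Since $\omega$ has mean zero on the connected set $\{r>d\}$, its $L^2$ norms on $\{r>d\}$ and on $\{r=d\}$ are at most $C\|\nabla\omega\|_{r>d}$. With Lemma \ref{lem:decay} we get
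\[
\|r\omega\|_{r>R\ep}\le C\|r^2\nabla\omega\|_{r>R\ep}\le CR^{-1}(I+G_1),
\]
where $C$ is independent of $R$. Also $\|\varphi\|_{r<R\ep}\le CR\ep\|\varphi_r\|_{r<R\ep}$. Hence
\[
I_0^2=-\int\varphi\,\omega\le\|\varphi/r\|\,\|r\omega\|_{r>R\ep}+\|\varphi\|_{r<R\ep}\|\omega\|\le CR^{-1}I(I+G_1)+CR\,I\,\|\varphi_r\|_{r<R\ep}.
\]
By Lemma \ref{lem:energy}, $I^2\le C(I_0^2+G_1^2)$. The claim follows by taking $R=R_2$ large.
\end{proof}

Nondegeneracy is used in the next step.

\begin{lemma}\label{lem:blowup}
For all small $\ep$, we have $I+\ep^{1/2}|e|\le C\ep^{-3}\|\bF\|$.
\end{lemma}

\begin{proof}
If not, there are solutions along a sequence $\ep\to0$ with
\[
I+\ep^{1/2}|e|=\ep^{1/2},\qquad\|\bF\|=o(\ep^{7/2}).
\]
Put $\varphi^*(s,Y)=\ep^{-1}\varphi(s,\ep Y)$ for $0<Y<d/\ep$. Lemma \ref{lem:strip} gives
\begin{equation}\label{nontrivial}
1\le C\big(\|\varphi^*_Y\|_{L^2(Y<R_2)}+|e|\big)+o(1).
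\end{equation}

\emph{Compactness.} The bounds on $I_0$ and $I_2$ show that $\varphi^*_Y$ and $\varphi^*_{YY}$ are bounded in $L^2(ds\,dY)$. Differentiate $f=X^s\varphi_s+X^r\varphi_r$ with respect to $r$. By Lemma \ref{lem:geom},
\[
|\varphi_{sr}|\le C\big(|\nabla f|+|\nabla\varphi|+r|\varphi_{rr}|\big)\qquad(r<d).
\]
So $\varphi^*_{sY}$ is bounded in $L^2(Y<R)$ for every $R$. Along a subsequence, $e\to e_\infty$ in $\cE$, and $\varphi^*_Y$ converges weakly in $H^1(Y<R)$ and strongly in $L^2(Y<R)$ for every $R$. We write the limit as $\p_Y\varphi_\infty$, with $\varphi_\infty(s,0)=0$. It belongs to $L^2(\Gamma\times(0,\infty))$ and has zero trace at $Y=0$. With $\dot Q=\p_re_\infty|_\Gamma$, we have, in $L^2$ on bounded sets,
\[
\ep^{-1}(\phi-\phi_\Gamma)(s,\ep Y)\longrightarrow\dot\Phi:=\varphi_\infty+Y(1-\xi(Y))\dot Q .
\]
Thus $\dot\Phi=\dot\Phi_Y=0$ at $Y=0$, and $\dot\Phi_Y-\dot Q\in L^2$.

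\emph{The limit equation.} The curl of \eqref{lin} is
\[
\{\Psi,\Delta\phi\}+\{\phi,w\}-\ep^2\Delta^2\phi=\p_yF_1-\p_xF_2 .
\]
Multiply it by $\ep$ and write it in the variables $(s,Y)$. The coefficients converge smoothly on bounded sets, because $\ep^{-1}(\Psi-\Psi_\Gamma)\to\Phi$ and $\ep w\to\Phi_{YY}$. The right side tends to zero in the sense of distributions, because $\ep^{-1/2}\|\bF\|\to0$. In the limit,
\[
\Phi_Y\dot\Phi_{sYY}-\Phi_s\dot\Phi_{YYY}+\dot\Phi_Y\Phi_{sYY}-\dot\Phi_s\Phi_{YYY}-\dot\Phi_{YYYY}=0,
\]
that is, $\p_Y\cL(\dot Q,\dot\Phi)=0$. So $\cL(\dot Q,\dot\Phi)=\Pi(s)$ for a distribution $\Pi$ on $\Gamma$.

Define $z$ by \eqref{z}. Since $\bar u-Q\in\cS$ and $\dot\Phi_Y-\dot Q\in L^2$, we have $z\in L^2$. Moreover $z$ is of class $H^1$ on bounded sets, with trace $-Q\dot Q$. By \eqref{Lz},
\[
z_s-\bar uz_{tt}-\mu(z+Q\dot Q)=\Pi(s).
\]
Test this with $\vartheta(s)g(t-n)$, where $\vartheta\in C^\infty(\Gamma)$, $g\in C_c^\infty(\R)$ and $\int g=1$, and let $n\to\infty$. The left side tends to zero, so $\Pi=0$.

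Lemma \ref{lem:fredholm}(ii) now gives $z\in\cS$. Hence $\dot\Phi=\Phi[\dot Q,\dot P]$ for some $\dot P\in\cS$. By nondegeneracy, $e_\infty=0$ and $\dot\Phi=0$, and therefore $\varphi_\infty=0$. This contradicts \eqref{nontrivial}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:linear}]
We have $\|\nabla\tilde e\|_{H^1}\le C\ep^{-1/2}|e|$. So for smooth solutions, Lemma \ref{lem:blowup} gives
\[
\|\bu\|_{H^1}\le C\ep^{-1}\big(I+\ep^{1/2}|e|\big)\le C\ep^{-4}\|\bF\| .
\]
Recall the Stokes estimate \cite{G}: if $-\Delta\bv+\nabla p=\mathbf g$, $\nabla\cdot\bv=0$ and $\bv|_\Gamma=0$, then $\|\bv\|_{H^{m+2}}\le C_m\|\mathbf g\|_{H^m}$. Since $|\bu^a|\le C$ and $|\nabla\bu^a|\le C/r$, it gives $\ep^2\|\bu\|_{H^2}\le C(\|\bF\|+\|\bu\|_{H^1})$. This proves the estimate for smooth solutions.

For fixed $\ep$, the operator in \eqref{lin} is a compact perturbation of the Stokes operator, so it is Fredholm of index zero. Elements of its kernel are smooth, and hence vanish. The operator is therefore invertible. Smooth $\bF$ give smooth solutions, so the estimate extends to all $\bF\in L^2$ by density.
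\end{proof}

\section{Existence for the error equations}\label{sec:nonlinear}

\begin{proposition}\label{prop:nonlinear}
Let $K\ge13$. For all small $\ep$, the system \eqref{NS} has a smooth solution $\bu^\ep=\bu^a+\bu$ with $\|\bu\|_{H^2}\le C\ep^{K-6}$. No other solution lies within distance $c\ep^6$ of $\bu^\ep$ in $H^1(\Omega)$. Given $m$ and $n$, we have $\|\bu\|_{H^m}=O(\ep^n)$ if $K$ is large enough.
\end{proposition}

\begin{proof}
Let $\mathcal T$ be the solution operator of \eqref{lin}, so that $\|\mathcal T\bF\|_{H^2}\le C\ep^{-6}\|\bF\|$. We have
\[
\|\bv\cdot\nabla\bv'\|+\|\bv'\cdot\nabla\bv\|\le C\|\bv\|_{H^2}\|\bv'\|_{H^1},\qquad\|\bR\|\le C\ep^K .
\]
So, for large $C_1$ and small $\ep$, the map $\bu\mapsto-\mathcal T(\bR+\bu\cdot\nabla\bu)$ sends the ball $\|\bu\|_{H^2}\le C_1\ep^{K-6}$ into itself, with Lipschitz constant $O(\ep^{K-12})$. Its fixed point gives the solution. Like every $H^1$ solution of \eqref{NS}, it is smooth.

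If $\bu^\ep+\bv$ is another solution, then $\bv=-\mathcal T(\bv\cdot\nabla\bv+\bu\cdot\nabla\bv+\bv\cdot\nabla\bu)$. Hence
\[
\|\bv\|_{H^2}\le C\ep^{-6}\big(\|\bv\|_{H^1}+\ep^7\big)\|\bv\|_{H^2}.
\]
This forces $\bv=0$ if $\|\bv\|_{H^1}\le c\ep^6$ with $c$ small.

For $m\ge1$, the Stokes estimate gives
\[
\ep^2\|\bu\|_{H^{m+2}}\le C\big(\ep^{K-m}+\ep^{-m-1}\|\bu\|_{H^{m+1}}+\|\bu\|_{H^{m+1}}^2\big).
\]
Each step of this induction loses a power of $\ep$ that does not depend on $K$. This proves the last claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Let $\bu^\ep$ be the solution for $K=13$. It is locally unique, and \eqref{vel} follows from \eqref{ansatz} and the embedding $H^2\subset L^\infty$.

For $K>13$, the approximations of orders $K$ and $13$ differ by $O(\ep^{12})$ in $H^1$. By local uniqueness, the corresponding solutions coincide for small $\ep$. Thus, given $m$ and $n$, we have $\|\bu^\ep-\nabla^\perp\Psi\|_{C^m(\overline\Omega)}=O(\ep^n)$ for all large $K$. On compact subsets of $\Omega$, the function $\Delta\Psi$ differs from the constant $\Delta\Psi_e=\Delta\psi_0+O(\ep)$ by an exponentially small function. The vorticity statement follows, with $a^\ep$ the mean of $\omega^\ep$ over $\{r>d\}$.
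\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:channel}]
By Theorem \ref{thm:profiles}(a) there is a unique profile, it is nondegenerate, and $\nabla^\perp\psi_0=(u_e(y),0)$ with $u_e$ as in \eqref{BW}. On the wall $y=j$, the Prandtl equation for the horizontal component of $\p_YP_0\,\bt$ is \eqref{Prch}. This gives the existence and uniqueness of $u_{p,j}$. Removing the cutoff $\chi$ in \eqref{vel} causes an exponentially small error. So Theorem \ref{thm:general} gives all the statements except the lower bound in (i).

For that bound, note that at distance $\ep Y$ from the wall $y=j$, with $0\le Y\le1$,
\[
|v^\ep|=\ep\,\Big|\int_0^Y\p_xu_{p,j}\,dY'\Big|+O(\ep^2).
\]
Since $\p_xu_{p,j}(x,0)=U_j'(x)$, the integral does not vanish identically unless $U_j$ is constant.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Hopf's lemma, $Q_*$ has no zeros. The space $\cE$ is spanned by $\psi_*$, so Theorem \ref{thm:profiles}(b) gives a nondegenerate profile with $\psi_0=a\psi_*$ and $a=1+O(\delta)$. It satisfies $\int_\Gamma Q_*(U^2-a^2Q_*^2)\,ds=O(\delta^2)$. Now apply Theorem \ref{thm:general}, and note that the layer in \eqref{vel} has $L^2$ norm $O(\ep^{1/2})$.
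\end{proof}

\section{Appendix: generic nondegeneracy}

We prove Theorem \ref{thm:profiles}(c) by the transversality method of Smale \cite{S}. We use the following unique continuation theorem \cite{M,SS}. If a smooth solution of a scalar linear parabolic equation of second order with smooth coefficients on $\Gamma_j\times\R$, with time variable $s$, vanishes for $t<0$, then it vanishes identically.

Fix the signs of $U$ on the components of $\Gamma$, and fix $\sigma$. Let $p_0\in\cO$ be a profile. We claim that
\begin{equation}\label{trans}
\operatorname{Ran}D\cF(p_0)+\big(\{0\}\times C^\infty(\Gamma)\big)=\cY .
\end{equation}
By Lemma \ref{lem:fredholm}(i), the left side is closed. A functional that annihilates it vanishes on $\{0\}\times H^{3/4}(\Gamma)$. It is therefore given by a function $\zeta\in e^{\sigma t}L^2$ such that
\[
\iint\zeta\,(z_s-\bar uz_{tt}-\mu z)\,ds\,dt=0
\]
for all smooth $z$ with bounded support, with no condition at $t=0$. Extend $\bar u>0$ and $\mu$ smoothly to $t<0$, and extend $\zeta$ by zero. Then $\zeta$ solves the adjoint equation on $\Gamma\times\R$, which is parabolic after reversing $s$. So $\zeta$ is smooth, and it vanishes by unique continuation. This proves \eqref{trans}.

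Hence there are a finite-dimensional space $T\subset C^\infty(\Gamma)$ and an open ball $\mathcal B'\subset\cO$ about $p_0$ such that $\cF$ is Fredholm of index zero on $\mathcal B'$, and $(p,g)\mapsto\cF(p)-(0,g)$ is a submersion on $\mathcal B'\times T$. Fredholm maps are locally proper \cite{S}, so $\cF$ is proper on a smaller closed ball $\mathcal B$ about $p_0$. Let $\mathcal Z$ be the set of smooth wall velocities with the given signs that have a degenerate profile in $\mathcal B$. By properness and Lemma \ref{lem:fredholm}(iii), $\mathcal Z$ is relatively closed.

For any such wall velocity $U$, the set
\[
\Sigma=\big\{(p,g)\in\mathcal B'\times T:\ \cF(p)=(0,\tfrac12U^2+g)\big\}
\]
is empty or is a smooth separable manifold of dimension $\dim T$. By Sard's theorem, the projection $\Sigma\to T$ has regular values $g$ arbitrarily close to $0$. For such $g$, the operator $D\cF(p)$ is onto, and hence invertible, whenever $(p,g)\in\Sigma$. Thus $\sqrt{U^2+2g}\notin\mathcal Z$, and $\mathcal Z$ is nowhere dense.

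Since $\cE\times\cX$ is separable, countably many balls $\mathcal B$ cover the profiles in $\cO$. Every profile lies in $\cO$ for some $\sigma=1/n$, and there are finitely many choices of signs. The wall velocities that have a degenerate profile therefore form a meagre set. \qed

\end{document}
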